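\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\ini}{in}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem*{thmzero}{Theorem 0}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\newtheorem{conj}[theo]{Conjecture}
\numberwithin{equation}{section}

\title[Canonical stability index and small volume]{A reduction of the canonical stability index\\ that holds down to very small volumes}
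\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Chen and Jiang bounded the canonical stability index of $n$-folds of sufficiently large volume by a number $M_n$ defined by lower dimensional varieties. Chen and Liu lowered this bound to the optimal one, $r_{n-1}$. We show that the volume need not be large. For all large $n$, the first theorem holds once $\vol(X)>M_n^{9-n}$. For infinitely many $n$, the second holds once $\vol(X)>r_{n-1}^{5-n}$. Both thresholds tend to zero doubly exponentially. They are nearly sharp, since the conclusions force $\vol(X)\ge M_n^{-n}$ and $\vol(X)\ge r_{n-1}^{-n}$ respectively. Both come from an explicit criterion valid in every dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth complex projective $n$-fold of general type. Its canonical stability index $r_s(X)$ is the least integer such that the pluricanonical map $\varphi_{m,X}$ is birational for all $m\ge r_s(X)$. By Hacon--McKernan \cite{HM}, Takayama \cite{Tak} and Tsuji \cite{Tsu}, in dimension $n$ this index has a finite maximum $r_n$, and $\vol(X)$ has a positive minimum $v_n$. Let $r_n^+$ be the maximal index among $n$-folds with $p_g>0$. One has $r_1=3$ and $r_2=5$ \cite{Bom}. In higher dimensions, Esser--Totaro--Wang \cite[Theorem 1.1]{ETW} proved that
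\begin{equation}\label{etw}
v_n<2^{-2^{n/2}}\qquad(n\ge3).
\end{equation}

Results of Bombieri \cite{Bom} and Todorov \cite{Tod} led McKernan to ask whether varieties of large volume behave like varieties of lower dimension. Put
$$M_n=\max\Big\{r_{n-1},\ \Big\lfloor 2\prod_{j=1}^{n-2}\Big(1+j\sqrt[j]{2/v_j}\Big)\Big\rfloor\Big\}.$$

\begin{thmzero}
\begin{itemize}
\item[(1)] {\rm (Chen--Jiang \cite{CJ})} For $n>3$ there is a constant $K(n)$ such that $\vol(X)>K(n)$ implies $r_s(X)\le M_n$.
\item[(2)] {\rm (Chen--Liu \cite{CL})} For $n\ge2$ there is a constant $K'(n)$ such that $\vol(X)>K'(n)$ implies $r_s(X)\le r_{n-1}$, and $p_g(X)>K'(n)$ implies $r_s(X)\le r_{n-1}^+$.
\end{itemize}
\end{thmzero}

Between these two results, Lacini \cite{Lac} obtained the bound $\max\{r_{n-1},(n-1)r_{n-2}+2\}$; see also Wang \cite{Wang}. The volume thresholds in these papers are large. They come from boundedness theorems, and for $n\ge4$ they are not explicit. The following example shows what room is left.

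\begin{exam}\label{ex}
(1) Products with curves of large genus show that $r_{n-1}$ cannot be lowered in Theorem 0(2), and that $r_n$ and $r_n^+$ are nondecreasing. Products with a curve of genus $2$ give $v_{n+1}\le2(n+1)v_n$.

(2) If $\varphi_{m,X}$ is birational, then $m^n\vol(X)\ge1$. So no hypothesis that ensures birationality can admit a variety of volume less than $m^{-n}$.
\end{exam}

Our main result is a converse to Example \ref{ex}(2). Set $r_0=r_0^+=0$ and $C_n=(2n)^{3n^3}$. Empty products equal $1$.

\begin{theo}\label{main}
Let $X$ be a smooth projective $n$-fold of general type, $n\ge2$, and let $0\le e\le n-1$. Then $\varphi_{m,X}$ is birational for every integer $m$ satisfying
$$m\ge\max\{r_{n-1},\,3n\,r_e\}\qquad\text{and}\qquad m^n\vol(X)>\Big(C_n\prod_{j=1}^e r_j\Big)^{2^{\,n-1-e}}.$$
If $p_g(X)>0$, the same holds with every $r_j$ replaced by $r_j^+$.
\end{theo}

The case $e=n-2$ replaces the large constants of Theorem 0 by very small ones.

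\begin{theo}\label{smallCJ}
For all sufficiently large $n$, Theorem {\rm 0(1)} holds with $K(n)=M_n^{9-n}$. Thus, for every smooth projective $n$-fold $X$ of general type,
$$\vol(X)>M_n^{9-n}\ \Longrightarrow\ r_s(X)\le M_n\ \Longrightarrow\ \vol(X)\ge M_n^{-n}.$$
\end{theo}

\begin{theo}\label{smallCL}
For infinitely many $n$, every smooth projective $n$-fold $X$ of general type satisfies
$$\vol(X)>r_{n-1}^{5-n}\ \Longrightarrow\ r_s(X)\le r_{n-1}\ \Longrightarrow\ \vol(X)\ge r_{n-1}^{-n}.$$
\end{theo}

By \eqref{etw}, these thresholds tend to zero doubly exponentially. The case $e=0$ shows that Theorem \ref{main} contains Theorem 0(2) in every dimension.

\begin{coro}\label{all}
Let $n\ge2$. If $\vol(X)>C_n^{2^{n-1}}/r_{n-1}^n$, then $r_s(X)\le r_{n-1}$. If $p_g(X)>n+2^nC_n^{2^{n-1}}$, then $r_s(X)\le r_{n-1}^+$.
\end{coro}

\begin{rema}
We do not obtain Theorem \ref{smallCL} for all large $n$. Our proof would need the sequence $r_n$ to grow regularly; see Section \ref{open}.
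\end{rema}

As in \cite{CJ,CL}, the plan is to find a fibration and to extend pluricanonical forms from its fibers, using a bound for log canonical thresholds on the fibers. In \cite{CL} that bound is Birkar's theorem \cite{Bir}. Our main new ingredient is Theorem \ref{lct}, a substitute that is explicit and \emph{linear} in the volume. It is proved in Section 3, and Section 4 derives an extension theorem from it. In Section 5 we find the fibration by means of the successive minima of Ambro--Ito \cite{AI}, and prove Theorem \ref{main}. Section 6 contains the proofs of Theorems \ref{smallCJ} and \ref{smallCL}.

\section{Preliminaries and notation}

\subsection{Conventions}
Inequalities between divisors are coefficientwise. We write $|L|_\bQ$ for the set of effective $\bQ$-divisors $D\sim_\bQ L$, and $\one=(1,\dots,1)$. Klt and lc pairs may have negative coefficients. If $E$ is a prime divisor over $W$, then $A_W(E)$ is its log discrepancy, and $\ord_ED$ is its coefficient in the pullback of a divisor $D$ on $W$. For vanishing theorems, multiplier ideals and Seshadri constants, see \cite{Laz}.

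\subsection{Forms and weights}
Let $W$ be a smooth projective variety. A \emph{form of degree $k$} is a nonzero rational section of $\omega_W^{\otimes k}$. A \emph{$\bQ$-form} is a formal product of forms with rational exponents. For a prime divisor $E$ on a smooth model $W'\to W$, the \emph{weight} of a $\bQ$-form $\eta$ is
$$w_E(\eta)=(\text{order of $\eta$ along $E$, computed on $W'$})+\deg\eta .$$
A regular form $s$ of degree $m$ has $w_E(s)\ge m$ for all $E$.

If $\deg\eta=1$, then $w_E(\eta)$ is the log discrepancy of $(W,-\dv\eta)$. So we may speak of lc and klt $\bQ$-forms of degree one, and of their lc places. On a log resolution, the lc places of an lc $\bQ$-form are the monomial divisorial valuations built on the components of weight zero. The weight of any $\bQ$-form resolved there is linear on each cone of such valuations.

\begin{lemm}\label{pert}
Let $\Phi,\rho,\gamma$ be $\bQ$-forms of degree one, with $\rho$ klt and $\Phi$ lc but not klt. Let $a$ be the maximum of $w_E(\gamma)/w_E(\rho)$ over the lc places $E$ of $\Phi$. For small rational $\varepsilon>0$, the $\bQ$-form $\Phi^{1+\varepsilon-\varepsilon a}\rho^{\varepsilon a}\gamma^{-\varepsilon}$ is lc, and its lc places are those of $\Phi$ at which the maximum is attained.
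\end{lemm}
\begin{proof}
By linearity, the maximum is attained at a component on a common log resolution. The new weight is $(1+\varepsilon-\varepsilon a)w_E(\Phi)+\varepsilon(aw_E(\rho)-w_E(\gamma))$. It suffices to inspect it on the finitely many components.
\end{proof}

\subsection{Flags and adjoint sections}
Let $Y=Y_0\supset\dots\supset Y_r$ be smooth projective varieties, each a divisor in the preceding one. Given a $\bQ$-divisor $B=B_0$ on $Y$, let $\nu_i(B)$ be the coefficient of $Y_i$ in $B_{i-1}$, and put $B_i=(B_{i-1}-\nu_i(B)Y_i)|_{Y_i}$. This defines $\nu(B)\in\bQ^r$ and $B^\flat:=B_r$. For a rational function or section $f$, put $\nu(f)=\nu(\dv f)$.

\begin{lemm}\label{flag}
Fix the flag and an ample $\bQ$-divisor $A$, and let $\delta>0$ be sufficiently small and rational. Suppose that $K_Y+B\sim_\bQ-A$, that $\nu(B)=(1-\delta)\one$, and that $(Y_r,B^\flat)$ is klt. Then there is a rational function $f$ with $\nu(f)=0$ such that $(Y,B-\dv f)$ is klt.
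\end{lemm}
\begin{proof}
The class $-(K_{Y_i}+B_i+\delta Y_{i+1})$ differs from $A|_{Y_i}$ by $\delta$ times a class that depends only on the flag. Hence it is ample. We construct $f_i$ on $Y_i$ by descending induction, starting from $f_r=1$.

On a log resolution $\mu$ write $\mu^*(K_{Y_i}+B_i+\delta Y_{i+1})=K+S+B'$, where $S$ is the strict transform of $Y_{i+1}$. Since $(Y_{i+1},B_{i+1}-\dv f_{i+1})$ is klt, $f_{i+1}$ is a section of $\lceil-B'\rceil|_S$. Kawamata--Viehweg vanishing gives $H^1(\lceil-B'\rceil-S)=0$, so $f_{i+1}$ lifts to a section $f_i$ of $\lceil-B'\rceil$. The crepant pullback of $B_i-\dv f_i$ is at most $(1-\delta)S+\{B'\}$, so it is klt.
\end{proof}

If $Y_r$ is a point and $L$ is big, the closure of $\nu(|L|_\bQ)$ is the Okounkov body $\Delta(L)$ \cite{LM}. It is convex, has Euclidean volume $\vol(L)/r!$, and varies continuously with $L$. Its rational interior points lie in $\nu(|L|_\bQ)$. As in the toric case, its interior lattice points give adjoint sections.

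\begin{coro}\label{count}
Let $L$ and $M$ be divisors on a smooth projective $d$-fold $W$, with $|M|$ generically finite and $L-dM$ big. Then $h^0(K_W+L)\ge\vol(L-dM)/d!$.
\end{coro}
\begin{proof}
After blowing up, cut out a full flag by general members of the free moving part of $|M|$. Then $\Delta(M)$ contains the standard simplex, so $\Delta(L)\supseteq\Delta(L-dM)+[0,1]^d$. Consider the points $p=\lfloor x\rfloor+\one$ with $x$ interior to $\Delta(L-dM)$. They are interior to $\Delta(L)$, and there are at least $\vol(L-dM)/d!$ of them.

Fix such a $p$, a small ample $A$ with $p$ interior to $\Delta(L-A)$, and a rational section $\xi$ of $K_W+L$ with $\nu(\xi)=p-\one$. For small $\delta$ choose $D\in|L-A|_\bQ$ with $\nu(D)=p-\delta\one$. Lemma \ref{flag}, applied to $B=D-\dv\xi$, gives a regular section $f\xi$ with $\nu(f\xi)=p-\one$. Sections with distinct values are linearly independent.
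\end{proof}

\section{A linear bound for log canonical thresholds}

Let $W$ be a smooth projective variety of dimension $d\ge1$. Let $N$ be any $\bQ$-divisor on $W$, with reduced support $N_{\rm red}$. Let $R_k$ consist of $0$ and the forms $\eta$ of degree $k$ such that
$$D(\eta):=\dv\eta-kN\ge0 .$$
Fix $m\ge1$ and assume:
\begin{itemize}
\item[(a)] $R_m$ defines a generically finite map;
\item[(b)] some nonzero $\sigma\in R_m$ satisfies $\dv\sigma\ge(m+1)N+N_{\rm red}$.
\end{itemize}
The main case is $N=0$, where $R=\bigoplus R_k$ is the canonical ring and (b) is automatic. Put $H=m(K_W-N)$ and $V=\vol(H)$. By (a), $V\ge1$. The \emph{width} of $H$ at a prime divisor $E$ over $W$ (compare \cite{Amb16}) is
$$\lambda_E(H)=\sup\{\ord_ED-\ord_ED'\ :\ D,D'\in|H|_\bQ\}.$$

\begin{theo}\label{lct}
Put $c_d=(2d+2)^{3d^3}$. Let $0\ne s\in R_m$ be regular on $W$. Then every prime divisor $E$ over $W$ satisfies
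$$\lambda_E(H)\le c_d\,V\cdot w_E(s)/m.$$
\end{theo}

The proof finds an extremal divisor on which forms of bounded degree already give a generically finite map. The width at such a divisor is bounded by the volume.

\begin{proof}
Write $S_l=R_{lm}$ and $\rho=s^{1/m}$, so that $w_E(\rho)\ge1$ for all $E$. Set
\begin{gather*}
b=d\,2^d(d+1)!,\qquad q=(2d+2)^{3d},\\
l_0=(d+3)b,\qquad l_1=(l_0+4)q^{d-1},\qquad l_2=(d+2)^2l_1 .
\end{gather*}
Then $l_0+4\le(2d+2)^{d+2}$ and $dl_2\le(2d+2)^{3d^2-2d+5}$. Hence
\begin{equation}\label{const}
(l_0+1)(dl_2)^{d-1}\le c_d .
\end{equation}

\step{Step 1. The dimension of $S_l$.}
By (b), for a form $\eta$ of degree $k$,
\begin{equation}\label{sigma}
\dv\eta\ge(k-1)N-N_{\rm red}\ \Longrightarrow\ \sigma\eta\in R_{k+m}.
\end{equation}
This applies to the sections of $K_W+L_k$, where $L_k=(k-1)K_W-\lfloor(k-1)N\rfloor$. Corollary \ref{count}, with $k=(l-1)m$ and $M=mK_W-\lceil mN\rceil$, gives $\dim S_l\ge(l-d-2)^dV/d!$ for $l>d+2$. On the other hand, the image of the map defined by $S_l$ has degree at least $\dim S_l-d$ and at most $l^dV$. Therefore
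\begin{equation}\label{dim}
(l/2)^dV/d!\le\dim S_l\le2l^dV\qquad(l\ge2d+4).
\end{equation}

\step{Step 2. Reduction to a pencil.}
We claim that for each $E$ there are $\eta_1,\eta_2\in S_{l_0}$ with
\begin{equation}\label{pencil}
\ord_E(\eta_1/\eta_2)\ge\lambda_E(H)-w_E(\rho).
\end{equation}
Let $t_0$ and $t_1$ be the infimum and supremum of $\ord_E$ on $|H|_\bQ$, and put $\lambda=t_1-t_0$.

Choose $\eta_2$ minimizing $t_*=\ord_ED(\eta_2)/l_0$. The moving part of $S_{l_0}$ has volume at least $\dim S_{l_0}-d\ge\dim S_{l_0}/(d+1)$. Take a flag beginning with $E$. By \eqref{dim}, the part $\nu_1\ge t_*$ of $\Delta(H)$ fills at least the fraction $d/b$ of its volume. By convexity it fills at most the fraction $1-((t_*-t_0)/\lambda)^d\le d(t_1-t_*)/\lambda$. Thus
$$\ord_ED(\eta_2)\le l_0t_1-l_0\lambda/b=l_0t_1-(d+3)\lambda .$$

To find $\eta_1$, put $k=(l_0-1)m$ and $x=(k-1)/m-d$. Let $a\ge0$ be the largest integer less than $xt_1+dt_0+\ord_E\{(k-1)N\}$. Let $\mu:W'\to W$ be a smooth model containing $E$ on which the moving part $M$ of $S_1$ is free. Since $\mu^*H-t_0E-M$ is $\bQ$-effective, $\mu^*L_k-aE-dM$ is big. By Corollary \ref{count}, $K_{W'}+\mu^*L_k-aE$ has a nonzero section $\eta$. Then $\eta_1=\sigma\eta\in S_{l_0}$. From
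$$D(\eta_1)=\big(\dv\eta-(k-1)N\big)+D(\sigma)-N$$
we get $\ord_ED(\eta_1)\ge xt_1+(d+1)t_0-A_W(E)-\ord_EN$. Also
$$w_E(\rho)=A_W(E)+\ord_EN+\ord_ED(s)/m\ge A_W(E)+\ord_EN+t_0/m.$$
As $l_0=x+d+1+1/m$, this gives $\ord_ED(\eta_1)\ge l_0t_1-(d+2)\lambda-w_E(\rho)$. This proves \eqref{pencil}.

Now fix a nonconstant $g=\eta_1/\eta_2$ with $\eta_1,\eta_2\in S_{l_0}$. Let $c>0$ be the largest number such that $\Phi=\rho g^{-c}$ is lc. Then $\ord_Eg\le w_E(\rho)/c$ for all $E$. By \eqref{const} and \eqref{pencil}, it is enough to prove $1/c\le l_0(dl_2)^{d-1}V$. We may assume $c<1$. At an lc place $E$ of $\Phi$,
$$1/c=\ord_Eg/w_E(\rho)\le\ord_Eg\le l_0\lambda_E(H).$$
So it remains to find \emph{one} lc place $E$ of $\Phi$ with
\begin{equation}\label{goal}
\lambda_E(H)\le(dl_2)^{d-1}V.
\end{equation}

\step{Step 3. The choice of $E$.}
The nonzero $\eta\in S_{l_1}$ define only finitely many functions $E\mapsto w_E(\eta)$ on the set of lc places of $\Phi$. To see this, expand $\eta$ as a power series at the generic point of a stratum of a log resolution. Monomial valuations there depend only on the ideal generated by the monomials occurring in $\eta$. In a finite dimensional space of series, the sum of these ideals has finitely many monomial generators. Outside finitely many proper subspaces, the ideal of $\eta$ equals that sum. Induction on the dimension gives the assertion.

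Consider the $\bQ$-span of these functions. If some $w_E(\eta)/w_E(\rho)$ is nonconstant, apply Lemma \ref{pert} with $\gamma=\eta^{1/(l_1m)}$. On the new, smaller set of lc places, the span has smaller dimension. After finitely many steps we reach an lc, non-klt $\bQ$-form $\Phi_1$ such that
\begin{equation}\label{rigid}
w_E(\eta)/w_E(\rho)\ \text{is constant on the lc places of $\Phi_1$, for each }0\ne\eta\in S_{l_1}.
\end{equation}

Next we break ties. On a log resolution, write the pullback of $K_W-N$ as ample plus effective, with simple normal crossings, and perturb the coefficients of the effective part. This gives a $\bQ$-form $\gamma$ of degree one, with $\dv\gamma\ge N$, such that $w_E(\gamma)/w_E(\rho)$ is maximal at exactly one lc place $E$ of $\Phi_1$. Lemma \ref{pert} yields an lc $\bQ$-form $\Phi_2$ whose only lc place is $E$. We prove \eqref{goal} for this $E$. Note that $\ord_Eg>0$.

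Put $\alpha=s^2\eta_2\in S_{l_0+2}$. All the perturbations were small, and every $\gamma$ entered with a negative exponent. So all exponents in $\alpha/\Phi_2$ are nonnegative, and
\begin{equation}\label{alpha}
\dv(\alpha/\Phi_2)\ge(\deg\alpha-1)N .
\end{equation}

\step{Step 4. Algebraically independent initial terms.}
Let $W'$ be a log resolution of $\Phi_2$, and let $T$ be a coordinate on $\bP^1$. Let $E^+$ be the exceptional divisor of the blow-up of $E\times\{0\}$ in $W'\times\bP^1$. It is a $\bP^1$-bundle over $E$. For $f\in\bC(W)^*$, let $\ini(f)$ be the restriction of $T^{-\ord_Ef}f$ to $E^+$. In a suitable fiber coordinate $\tau$, it equals $\tau^{\ord_Ef}$ times a function on $E$.

For a finite dimensional subspace $U\subset\bC(W)$, the $\ini(f)$ with $f\in U$ span a space $\ini(U)$ of dimension $\dim U$. Its nonzero elements are the restrictions of the elements of $U[T^{\pm1}]$ of order zero along $E^+$. The spaces $I_l=\ini(S_l/s^l)$ increase with $l$ and contain $1$. Let $j(l)\ge1$ be the transcendence degree of $\bC(I_l)$. \emph{We claim that $j(l_1)=d$.}

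Suppose not. Then $j(l)=j(ql)=j<d$ for some $l\ge l_0+4$. Let $Z$ be a smooth projective model of the algebraic closure of $\bC(I_l)$ in $\bC(E^+)$, on which $I_l$ defines a morphism. Then $I_{ql}\subset\bC(Z)$. Blow up further to get a smooth $Y\to W\times\bP^1$ on which $E^+$ is smooth and maps to $Z$. General elements $y_1,\dots,y_j\in I_l$ cut out a flag on $Z$ ending at a general point. Its valuation $\nu_Z$ sends $y_1,\dots,y_j$ to the standard basis. Taking preimages gives a flag
$$Y\supset E^+\supset\dots\supset G,$$
where $G$ is a general fiber of $E^+\to Z$.

Let $Q$ be the convex hull of $\nu_Z(I_{ql}\setminus0)$. It contains at least $\dim S_{ql}$ lattice points. A $j$-dimensional lattice polytope has at most $j!\vol(Q)+j\le(j+1)!\vol(Q)$ lattice points (Blichfeldt's bound). So the set $\Pi$ of points $\lfloor x\rfloor+\one$, with $x\in q^{-1}Q$ rational, satisfies
\begin{equation}\label{Pi}
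\#\Pi\ge\frac{\vol(Q)}{q^j}\ge\frac{\dim S_{ql}}{d!\,q^{d-1}}.
\end{equation}

Put $B_0=-\dv_Y(\Phi_2\wedge\dlog T)$. It has coefficient $1$ along $E^+$. Since $E$ is the only lc place of $\Phi_2$, the only non-klt places of the induced pair on $E^+$ are the sections $\tau=0$ and $\tau=\infty$. The function $\ini(g)\in\bC(Z)$ has nonzero order along both, so neither dominates $Z$. Hence $\nu(B_0)=(1,0,\dots,0)$ and $(G,B_0^\flat)$ is klt. Let $A$ be an ample $\bQ$-divisor on $Y$ that is at most the pullback of the big divisor $D(s)+\{T=0\}$. We take the flag general with respect to $A$ and $\dv T$ too.

Let $p=\lfloor x\rfloor+\one\in\Pi$. For small rational $\delta>0$ we have $p-\delta\one\in x+[0,1]^j$. Lift elements of $I_{ql}$, and the $y_i$, to $Y$. We can then form a product $\psi$ of nonnegative rational powers of these lifts such that
$$\nu(\psi)=(0,p-\delta\one),\qquad\dv\psi\ge-(j+1)l\,D(s)\ \text{ on }W\times\bC^*.$$
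Let $\phi$ be a lift of $\prod y_i^{p_i-1}$, and put
$$B=B_0-\varepsilon A+(\varepsilon\nu_1(A)-\delta)\dv T+\dv(\psi/\phi).$$
Then $K_Y+B\sim_\bQ-\varepsilon A$ and $\nu(B)=(1-\delta)\one$. The restriction of $\psi/\phi$ to $E^+$ comes from $Z$, so it does not contribute to $B^\flat$. Thus $(G,B^\flat)$ is klt for $0<\delta\ll\varepsilon\ll1$.

Lemma \ref{flag} gives $f$ with $\nu(f)=0$ such that all coefficients of $B-\dv f$ are less than $1$. Put $l'=(j+1)l+1$ and $k=\deg(\alpha s^{l'})$. By \eqref{alpha},
$$\dv(f\phi\,\alpha s^{l'})\ge\lfloor(k-1)N\rfloor\quad\text{on }W\times\bC^*.$$
By \eqref{sigma}, $f\phi\in U[T^{\pm1}]$, where $U=S_{l'+l_0+3}/(\sigma\alpha s^{l'})$. Since $\nu(f\phi)=(0,p-\one)$, the restrictions to $E^+$ of these functions, for $p\in\Pi$, are linearly independent. As $l'+l_0+3\le(d+1)l$, we get $\#\Pi\le\dim S_{(d+1)l}$. With \eqref{dim} and \eqref{Pi} this gives $q\le2(2d+2)^d(d!)^2$, which is false. The claim follows.

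Choose $s_1,\dots,s_d\in S_{l_1}$ such that the $\ini(s_i/s_0)$ are algebraically independent, where $s_0=s^{l_1}$. A unimodular monomial change turns the $s_i/s_0$ into functions $u_0,\dots,u_{d-1}$ with $\ord_Eu_0\ne0$ and $\ord_Eu_i=0$ for $i>0$. The restrictions $\bar u_1,\dots,\bar u_{d-1}$ to $E$ are algebraically independent. So $\omega=\dlog u_0\wedge\dots\wedge\dlog u_{d-1}$ has $w_E(\omega)=0$, and its residue is a nonzero multiple of $\bar\omega=\bigwedge_{i>0}\dlog\bar u_i$.

\step{Step 5. Coordinates of bounded degree on $E$.}
The exponents in the $u_i$ may be large, so we differentiate to obtain functions of bounded degree. Assume $d\ge2$. The $\bQ$-form $h=\Phi_1/\omega$ has degree zero and order zero along $E$. Write $\dlog h=\sum h_i\dlog u_i$. The $h_i$ are regular at the generic point of $E$, and on $E$ we have $\dlog\bar h=\sum_{i>0}\bar h_i\dlog\bar u_i$. \emph{We claim that $\bar h_1,\dots,\bar h_{d-1}$ are algebraically independent.}

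Suppose not. We argue as for the linearity of the fibers of a Gauss map. In the local coordinates $\log\bar u_i$, the differential of $(\bar h_i):E\dashrightarrow\bC^{d-1}$ is the Hessian of $\log\bar h$, so it is symmetric. Its kernel is the orthogonal complement of the tangent space to the image, hence is constant along a general fiber. So the general fibers are locally linear of positive dimension in these coordinates. Being algebraic, they map under $(\bar u_i)$ to dense subsets of cosets of subtori.

There are only countably many subtori. So after a monomial change of $u_1,\dots,u_{d-1}$, the derivation $\partial/\partial\log\bar u_1$ kills every $\bar h_i$. By symmetry, $\bar h_1$ is a constant $\kappa$. Let $\Theta$ be a divisor over $E$ dominating one of the divisors $\{\bar u_1=0\}$, $\{\bar u_1=\infty\}$ of $(\bP^1)^{d-1}$. Then
$$w_\Theta(\bar\omega)=0,\qquad\ord_\Theta\bar u_1\ne0,\qquad\ord_\Theta\bar h=\kappa\ord_\Theta\bar u_1 .$$
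For one of the two choices, $w_\Theta(\bar h\bar\omega)\le0$. Up to a constant, $\bar h\bar\omega$ is the residue of $\Phi_1$. By adjunction on a log resolution of $\Phi_1$ and $u_1$, the center of $\Theta$ is therefore a stratum of the components of weight zero for $\Phi_1$. By \eqref{rigid}, $u_1$ has order zero along all these components, because it has order zero along $E$. So $u_1$ is a unit at the generic point of that stratum. This contradicts $\ord_\Theta\bar u_1\ne0$ and proves the claim.

Fix a form $\theta$ of degree one. For $\bQ$-forms $\xi_i=f_i\theta^{k_i}$ define
$$[\xi_0,\dots,\xi_d]=\sum_i(-1)^ik_i\bigwedge_{a\ne i}\dlog f_a .$$
This bracket does not depend on $\theta$, turns products into sums in each argument, and has at most simple poles on every model. If all $\xi_i$ lie in $R$, then $\xi_0\cdots\xi_d[\xi_0,\dots,\xi_d]$ is regular off $N_{\rm red}$, and \eqref{sigma} gives
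\begin{equation}\label{jac}
\sigma\,\xi_0\cdots\xi_d\,[\xi_0,\dots,\xi_d]\in R .
\end{equation}

The form $\omega$ is a constant multiple of $[s_0,\dots,s_d]$. So $h$ is a product of rational powers of elements of $R$ of degree at most $(d+2)l_1m$. We have $mh_i\omega=[s,u_0,\dots,h,\dots,u_{d-1}]$, with $h$ in place of $u_i$. Hence each $h_i$ is a linear combination of functions $[\xi_0,\dots,\xi_d]/\omega$, where the $\xi_a\in R$ have degree at most $(d+2)l_1m$. These functions are regular at the generic point of $E$. Multiplying numerator and denominator by $\sigma\prod\xi_a\prod s_a$ and using \eqref{jac}, we write each as a ratio of two elements of $R$ of the same degree, at most $l_2m$. By the claim, $d-1$ of these ratios, say $a_i/b_i$, have algebraically independent restrictions to $E$.

\step{Step 6. Conclusion.}
Put $\beta=s\prod b_i$, with $\beta=s$ if $d=1$. Its degree $k$ is at most $dl_2m$. Take the flag given by $E$ and the level sets of the $(a_i/b_i)|_E$ through a general point of $E$. The span of $\beta$ and the $\beta a_i/b_i$ lies in $R_k$. It shows that $\Delta(\frac kmH)$ contains a unimodular $(d-1)$-simplex in a hyperplane $\nu_1={\rm const}$. The width of this convex body in the direction $\nu_1$ is $\frac km\lambda_E(H)$. Comparing volumes gives $(k/m)^dV\ge(k/m)\lambda_E(H)$, which implies \eqref{goal}.
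\end{proof}

\section{The restriction of pluricanonical forms}

Let $X$ be a smooth projective $n$-fold of general type. By \cite{BCHM}, we may assume that $X$ maps to its canonical model $X_0$. Write $K_X=P+N$, where $P$ is the pullback of $K_{X_0}$ and $N\ge0$. Every regular form $\eta$ of degree $k$ on $X$ has $\dv\eta\ge kN$.

Let $f:X\to Z$ be a fibration whose very general fiber $F$ has dimension $d$, with $0<d<n$. Then $K_F=P_F+N_F$, where $P_F=P|_F$ and $N_F=N|_F$. Let $\pi:F\to\bar F$ be the birational contraction defined by $P_F$. The next definition is a variant of condition (B) of \cite{CJ}.

\begin{defi}
Let $t>0$ be rational. We say that $f$ satisfies $(B_t)$ if each very general fiber $F$ is an irreducible component of the base locus of some linear system $\mathfrak d_F\subseteq|qP|$ whose members have multiplicity greater than $2q(n-d)/t$ along $F$.
\end{defi}

We assume $(B_t)$ in the rest of this section. The first lemma follows Kawamata's subadjunction \cite{Kaw}, which is used for the same purpose in \cite{CL}.

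\begin{lemm}\label{lift}
Let $F$ be a very general fiber. There is $\Gamma\in|tP_F|_\bQ$ with the following property. If $k\ge t+1$ and $\eta\in H^0(kK_F)$ is such that $(F,\Gamma+(k-1)N_F-\dv\eta)$ is klt, then $\eta$ extends to a section of $kK_X$.

Moreover, any two distinct very general fibers can be labeled $F,F'$, and $\Gamma$ can be chosen, so that these extensions vanish on $F'$.
\end{lemm}
\begin{proof}
Average many general members of $\mathfrak d_F$, scale to the log canonical threshold at the generic point of $F$, and break ties. We get $D\in|t'P|_\bQ$, with $t'<t/2$, such that over the generic point of $F$ the pair $(X,D)$ is lc with a unique lc place $E$, whose center is $F$.

Given two fibers, do this for the first. If $(X,D)$ is not klt along the second, call the second $F'$. Otherwise, start from $(1+\varepsilon)D$, which is klt at the generic point of the second fiber and not lc along the first. Add members of the system of the second fiber as above, break ties by a much smaller perturbation, and call the first fiber $F'$. In both cases we obtain $D$ as before, now with $t'<t$, and $(X,D)$ is not klt along $F'$.

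On a log resolution $\mu$ of $D+N$, write $\mu^*(K_X+D)=K+E+B$. Let $g:E\to F$ be the induced map, and put $B_E=B|_E$. By relative vanishing, the ideal $\mu_*\OO(\lceil-B\rceil)$ surjects onto $g_*\OO_E(\lceil-B_E\rceil)$. So the latter is a nonzero ideal of $\OO_F$, and $g:(E,B_E)\to F$ is a klt-trivial fibration. Its discriminant $B_F$ is effective. Indeed, a negative coefficient along $\Theta$ would give $\lceil-B_E\rceil\ge g^*\Theta$ over the generic point of $\Theta$.

By Ambro's theorem \cite[Theorem 0.2]{Amb04}, there is a smooth model $\tau:F_1\to F$ with
$$K_{F_1}+B_{F_1}+M\sim_\bQ\tau^*(K_F+t'P_F),$$
where $M$ is nef and the discriminant on each higher model is the crepant pullback of the discriminant $B_{F_1}$. The negativity lemma gives $B_{F_1}+K_{F_1/F}\ge0$. Add to this divisor a member of $|M+(t-t')\tau^*P_F|_\bQ$. The sum is $\tau^*\Gamma$ for some $\Gamma\in|tP_F|_\bQ$. By the definition of the discriminant, for any $\bQ$-divisor $\Theta$ on $F$, if $(F,\Gamma+\Theta)$ is klt then so is $(E,B_E+g^*\Theta)$.

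Hence $g^*\eta$ is a section of $L|_E$, where $L=k\mu^*K_X-\lfloor B+(k-1)\mu^*N\rfloor$. We have
$$L-E\sim_\bQ K+\{B+(k-1)\mu^*N\}+(k-1-t')\mu^*P,$$
so $H^1(L-E)=0$ and $g^*\eta$ lifts. The negative part of $B$ is exceptional, so the lift is a section of $kK_X$. It vanishes on $F'$, since $F'$ lies in the image of a component of $B$ with coefficient at least $1$.
\end{proof}

Part (2) of the next lemma is a form of the inequalities of \cite{HM,Tak}.

\begin{lemm}\label{compare}
Let $\Gamma$ be as in Lemma \ref{lift}.
\begin{itemize}
\item[(1)] $\lceil N_F\rceil\le\Gamma$ along every prime divisor not contracted by $\pi$.
\item[(2)] $\vol(F)\le(1+t)^dP_F^d$. If $\varphi_{r,F}$ is birational, the Seshadri constant of $P_F$ at a general point is at least $1/((1+t)r)$.
\end{itemize}
\end{lemm}
\begin{proof}
(1) Let $\Theta$ be such a divisor, and let $k-1$ be large and divisible. Then $\pi_*(\OO_F(K_F+(k-1)P_F)\otimes\mathcal J(\Gamma))$ is globally generated. So it has a section $\xi$ of order $\lfloor\ord_\Theta\Gamma\rfloor$ along $\Theta$. The form of degree $k$ with divisor $\dv\xi+(k-1)N_F$ extends to $X$ by Lemma \ref{lift}. Therefore $\dv\xi\ge N_F$.

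(2) On a higher model of $F$, write the pullback of $|rK_F|$ as $|M|+G$ with $|M|$ free. Omitting pullbacks,
$$(1+t)P_F-M/r\sim_\bQ\Gamma-N_F+G/r .$$
The right side is anti-nef over $\bar F$, and its pushforward to $\bar F$ is effective by (1). So it is effective by the negativity lemma. This gives the Seshadri bound. Taking $r$ large and divisible gives the volume bound.
\end{proof}

\begin{theo}\label{ext}
Assume that $f$ satisfies $(B_t)$, that $m\ge2$, and that $\varphi_{m,F}$ is generically finite. Assume also one of the following:
\begin{itemize}
\item[(i)] $2c_d\,t\,m^{d-1}\vol(F)\le1$;
\item[(ii)] $2^{2d+1}c_d\,t\,m^{d-1}P_F^d\le1$, and $\varphi_{m+1,X}$ is generically finite.
\end{itemize}
Then $H^0(X,mK_X)\to H^0(F_1,mK_{F_1})\oplus H^0(F_2,mK_{F_2})$ is surjective for any two distinct very general fibers $F_1,F_2$.
\end{theo}
\begin{proof}
\emph{Case} (i). Since $m^d\vol(F)\ge1$, we have $t\le m-1$. Let $\Gamma$ be as in either part of Lemma \ref{lift}. Let $0\ne s\in H^0(mK_F)$, and put $\Xi=\frac1m\dv s$. Since $P_F$ is semiample, Theorem \ref{lct} for the canonical ring of $F$ gives
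\begin{equation}\label{half}
\ord_E\Gamma\le\frac tm\lambda_E(mK_F)\le\frac{w_E(s)}{2m}=\frac12\big(A_F(E)+\ord_E\Xi\big)
\end{equation}
for every $E$ over $F$. In particular, $(F,\Gamma-\Xi)$ is klt.

Let $\Theta$ be a component of $N_F$, with coefficient $x>0$, that is not contracted by $\pi$. By Lemma \ref{compare}(1) and \eqref{half}, $\ord_\Theta\Xi\ge2\lceil x\rceil-1\ge x$. As $\Xi-N_F\sim_\bQ P_F$ is $\pi$-trivial, the negativity lemma gives $\Xi\ge N_F$. Hence
$$\Gamma+(m-1)N_F-\dv s\le\Gamma-\Xi,$$
and Lemma \ref{lift} applies to $s$. So all sections on each fiber extend, and for one of the two fibers the extensions can be taken to vanish on the other. Surjectivity follows.

\emph{Case} (ii). By Case (i), it suffices to show $\vol(F)\le2^dP_F^d$. For $t\le1$ this follows from Lemma \ref{compare}(2). Let $t>1$, and put
$$m'=m+1,\qquad H=m'P_F,\qquad V=H^d\ge1 .$$
Then $2^{d+2}c_dVt\le m'$. Set $N'=N_F-\frac2{m'}\lceil N_F\rceil$ and $H'=m'(K_F-N')=H+2\lceil N_F\rceil$. By Lemma \ref{compare}(1),
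$$H'\cdot H^{d-1}\le(1+2t/m')V\le2V.$$
The Khovanskii--Teissier inequality, applied to Fujita approximations of $H'$, gives $\vol(H')\le2^dV$.

The restrictions to $F$ of the sections of $m'K_X$ define a generically finite map. Any nonzero one, $s$, satisfies $\dv s\ge m'N_F\ge(m'+1)N'+N'_{\rm red}$. So Theorem \ref{lct} applies to $(F,N',m')$ with $\sigma=s$.

Suppose that $N_F$ has a component $\Theta$, with coefficient $x>0$, that is not contracted by $\pi$. Put $\lambda=\lambda_\Theta(H)$. Lemma \ref{compare}(1) gives $\lceil x\rceil\le t\lambda/m'$. Therefore
$$\lambda\le\lambda_\Theta(H')\le2^dc_dV\Big(1+x+\frac\lambda{m'}\Big)\le3\cdot2^dc_dV\frac{t\lambda}{m'}<\lambda,$$
a contradiction. So $N_F$ is $\pi$-exceptional, and $\vol(F)=P_F^d$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollary \ref{all}}

\subsection{Successive minima}
Keep the notation $K_X=P+N$, and let $L=mP$. Fix a countable algebraically closed field $k_0$ over which everything is defined. Call $x\in X$ \emph{generic} if it lies on no proper subvariety defined over $k_0$. All generic points are conjugate under ${\rm Aut}(\bC/k_0)$.

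For $u\ge0$, let $\Bs_u(x)$ be the intersection of the supports of all $D\in|L|_\bQ$ with $\mult_xD>u$; it is $X$ if there are none. For generic $x$ put
$$y_j=\inf\{u\ :\ \dim_x\Bs_u(x)>j\},\qquad0\le j\le n-1 .$$
These are the successive minima of Ambro--Ito, listed in increasing order. By \cite{AI}, $y_0>0$ is the Seshadri constant of $L$ at a very general point, and the analogue of Minkowski's second theorem holds:
\begin{equation}\label{mink}
L^n\le n!\,y_0y_1\cdots y_{n-1}.
\end{equation}

We also use the differentiation argument of Ein--K\"uchle--Lazarsfeld \cite[\S2]{EKL}, as in \cite[\S3]{AI}. If $x$ is generic and $Y$ is a component of $\Bs_u(x)$ through $x$, then
\begin{equation}\label{diff}
\mult_YD\ge\mult_xD-u\qquad\text{for all }D\in|L|_\bQ .
\end{equation}
Indeed, a section of $qL$ of multiplicity $p$ at $x$ moves in a family with $x$. Its derivatives of order less than $p-qu$ in the parameter vanish on $\Bs_u(x)$. The family of the subvarieties $Y$ dominates $X$, so these derivatives compute the multiplicity along it.

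A gap between consecutive minima produces a fibration. For the Seshadri constant, this idea goes back to Nakamaye \cite{Nak} and Hwang--Keum \cite{HK}.

\begin{lemm}\label{gap}
Suppose $y_j>3y_{j-1}$, where $1\le j\le n-1$. After a birational modification, $X$ has a fibration with $j$-dimensional very general fiber $F$ such that:
\begin{itemize}
\item[(1)] it satisfies $(B_t)$ for some $t\le4nm/y_j$;
\item[(2)] $L^j\cdot F\le2^{n-j}n!\,y_0\cdots y_{j-1}$;
\item[(3)] the Seshadri constant of $L|_F$ at a very general point is $y_0$.
\end{itemize}
\end{lemm}
\begin{proof}
Put $u=y_j/3$, so that $\dim_x\Bs_v(x)=j$ for $u\le v<y_j$. Let $Y$ be a $j$-dimensional component of $\Bs_u(x)$ through $x$. Let $x'\in Y$ be generic over $k_1=\overline{k_0(x)}$. Since $x\in Y$, the point $x'$ is also a generic point of $X$. By \eqref{diff}, $\Bs_u(x')\subseteq\Bs_{2u}(x)$.

The closure over $k_1$ of a component of $\Bs_u(x')$ through $x'$ is irreducible, contains $Y$, and lies in $\Bs_{2u}(x)$. So it equals $Y$. Thus $Y$ is the only component of $\Bs_u(x')$ through $x'$. By conjugation, every generic $x$ lies on a unique component $Y_x$ of $\Bs_u(x)$, which is defined over $k_0(x)$. We have also shown $Y_{x'}=Y_x$. So $x\mapsto[Y_x]$ is a rational map to the Chow variety, and the closures of its very general fibers are the $Y_x$. Resolving it gives the fibration.

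For $j\le i\le n-1$, choose a rational $u_i<y_i$ with $u_i-u>y_i/2$. For suitable $q$, the members of $|qL|$ of multiplicity greater than $qu_i$ at $x$ form a system with base locus $\Bs_{u_i}(x)$. This locus has dimension at most $i$ at $x$. By \eqref{diff}, the members have multiplicity greater than $qy_i/2$ along $Y_x$. The case $i=j$ gives $(B_t)$ for every rational $t\ge4(n-j)m/y_j$, which proves (1).

General members of these systems, taken in the order $i=n-1,\dots,j$, meet properly near $x$. Since $L$ is nef, we get $L^n\ge(L^j\cdot Y_x)\prod_{i\ge j}(y_i/2)$. Now \eqref{mink} gives (2).

Finally, a curve $C$ through $x$ with $L\cdot C<u\mult_xC$ lies in $\Bs_u(x)$, hence in $Y_x$. As $y_0<u$, this gives (3).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose that $\varphi_{m,X}$ is not birational. The hypotheses persist when $m$ increases, so we may assume $m=r_s(X)-1$. Then $\varphi_{m+1,X}$ is birational.

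If $(m-1)P$ had Seshadri constant greater than $2n$ at very general points, Nadel vanishing would show that $|mK_X|$ separates any two of them. Hence
\begin{equation}\label{y0}
y_0\le\frac{2nm}{m-1}\le4n .
\end{equation}
We bound the other minima in turn. Suppose $y_j>3y_{j-1}$, and take $F$ and $t$ from Lemma \ref{gap}.

\step{Case 1. $j\le e$.}
Lemmas \ref{compare}(2) and \ref{gap}(3) give $y_0\ge m/((1+t)r_j)$. By \eqref{y0} and $m\ge3nr_j\ge18$,
$$t\ge\frac{m-1-2nr_j}{2nr_j}\ge\frac m{8nr_j}.$$
So $y_j\le4nm/t\le32n^2r_j$.

\step{Case 2. $j>e$.}
The map $\varphi_{m,F}$ is birational, because $m\ge r_{n-1}\ge r_j$. The conclusion of Theorem \ref{ext} would make $\varphi_{m,X}$ birational. So the inequality in (ii) fails, that is, $m/t<2^{2j+1}c_j\,(L^j\cdot F)$. By Lemma \ref{gap},
$$y_j\le\kappa\,y_0\cdots y_{j-1},\qquad\text{where }\kappa=4n\cdot4^nn!\,c_{n-1}.$$

Define $Y_0=4n$, then $Y_j=3^j\cdot32n^2r_j$ for $1\le j\le e$, and $Y_j=\kappa Y_0\cdots Y_{j-1}$ for $j>e$. We always have $Y_j\ge3Y_{j-1}$. So the two cases give $y_j\le Y_j$ for all $j$, by induction. For $j>e$ we have $\kappa Y_0\cdots Y_j=(\kappa Y_0\cdots Y_{j-1})^2$. By \eqref{mink},
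$$m^n\vol(X)=L^n\le\kappa Y_0\cdots Y_{n-1}=(\kappa Y_0\cdots Y_e)^{2^{n-1-e}}.$$
Finally, $c_{n-1}=(2n)^{3(n-1)^3}$, so
\begin{align*}
\frac{\kappa Y_0\cdots Y_e}{r_1\cdots r_e}&\le16n^2\,4^n\,n!\,(32n^2)^{n-1}\,3^{n^2/2}\,c_{n-1}\\
&\le(2n)^{n^2/2+6n-1+3(n-1)^3}\le C_n .
\end{align*}
This contradicts the hypothesis on the volume.

If $p_g(X)>0$, every fiber $F$ used above has $p_g(F)>0$. The same proof then works with $r_j^+$ in place of $r_j$.\qed

\subsection{Proof of Corollary \ref{all}}
The first assertion is the case $e=0$. For the second, suppose $m=r_s(X)-1\ge r_{n-1}^+$. Since $\varphi_{m+1,X}$ is birational,
$$2^nm^n\vol(X)\ge(m+1)^n\vol(X)\ge h^0((m+1)K_X)-n\ge p_g(X)-n .$$
Then $\varphi_{m,X}$ is birational by Theorem \ref{main}, a contradiction.\qed

\section{Proof of Theorems \ref{smallCJ} and \ref{smallCL}}

Put $\rho_j=\log r_j$ and $\ell_j=\max\{0,-\frac1j\log v_j\}$. By \eqref{etw} and Example \ref{ex}(2),
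\begin{equation}\label{lower}
\rho_j\ge\ell_j\ge2^{j/2}(\log2)/j\qquad(j\ge3).
\end{equation}

\subsection{Proof of Theorem \ref{smallCL}}
Let $\theta=1.41<\sqrt2$. By \eqref{lower}, $\rho_j/\theta^j\to\infty$. So for infinitely many $n$ we have $\rho_j/\theta^j\le\rho_{n-1}/\theta^{n-1}$ for all $j\le n-1$. For these $n$,
$$r_{n-2}\le r_{n-1}^{1/\theta},\qquad r_1\cdots r_{n-2}\le r_{n-1}^{1/(\theta-1)}\le r_{n-1}^{2.44}.$$
If $n$ is also large, \eqref{lower} gives $3nr_{n-2}\le r_{n-1}$ and $(C_nr_1\cdots r_{n-2})^2\le r_{n-1}^5$. Now apply Theorem \ref{main} with $e=n-2$. The second implication is Example \ref{ex}(2).\qed

\subsection{An auxiliary upper bound}
For Theorem \ref{smallCJ} we need to know that the low dimensions contribute little. The passage below from thresholds to local volumes and then to Cartier indices is a known one; see for instance \cite{XZ,HQZ}.

\begin{prop}\label{upper}
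For every $n\ge1$, one has $r_n\le(2n)^{8n^42^n}$.
\end{prop}
\begin{proof}
We use induction on $n$; the case $n=1$ is clear. Let $n\ge2$ and $r=r_s(X)>r_{n-1}$. Theorem \ref{main} with $e=0$ gives $V:=r^n\vol(X)\le2^nC_n^{2^{n-1}}$. Hence $U:=2nc_nV\le C_n^{2^n}$. It suffices to show $r\le U^{2n+1}$, and we may assume $r\ge2c_nV$.

Write $\lambda_E=\lambda_E(rK_X)$, which is the supremum of $\ord_E$ on $|rK_{X_0}|_\bQ$. A regular form $s$ of degree $r$ has $w_E(s)/r\le A_{X_0}(E)+\lambda_E/r$. So Theorem \ref{lct} gives
\begin{equation}\label{true}
\lambda_E\le2c_nV\,A_{X_0}(E)\qquad\text{for every }E.
\end{equation}
If $E$ lies over a closed point $x\in X_0$, counting conditions on sections gives $1\le V\le\lambda_E^n\vol(\ord_E)$. The local volume of $X_0$ at $x$ is the infimum of $A_{X_0}(E)^n\vol(\ord_E)$ over such $E$ \cite{LX}. It is therefore at least $(2c_nV)^{-n}$. By Xu--Zhuang \cite{XZ}, the Cartier index of $K_{X_0}$ at $x$ is at most $n^n$ divided by the local volume. So it is at most $I=\lfloor U^n\rfloor$.

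Let $R$ be the canonical ring, and let $M=R/\mathfrak p$ for a homogeneous prime $\mathfrak p\ne R_+$. By the index bound and Serre's theorem, there are nonzero homogeneous $a,b\in M$ with $i=\deg a-\deg b\in[1,I]$. The Hilbert series satisfy
$$z^{\deg b}(1-z^i)\,h_M(z)=h_{M/aM}(z)-h_{M/bM}(z).$$
By prime filtrations and induction on the dimension, $h_R(z)\prod_{i\le I}(1-z^i)^{n+1}$ is a polynomial. So, for large $k$, the plurigenera $h^0(kK_{X_0})$ satisfy a linear recurrence of order $J=(n+1)I(I+1)/2$.

For $k\ge2$ they equal the quasi-polynomial $\chi(\OO(kK_{X_0}))$, so the recurrence holds on this whole range. Hence $|kK_{X_0}|\ne\emptyset$ for some $k$ with $2\le k\le J+1\le nI^2$. A component $E$ of a member has $A_{X_0}(E)=1$ and $\lambda_E\ge r/k$. By \eqref{true}, $r\le2c_nVk\le U^{2n+1}$.
\end{proof}

\subsection{Proof of Theorem \ref{smallCJ}}
Put $\Lambda_j=\ell_1+\dots+\ell_j$ and $\mu_j=(\rho_1+\dots+\rho_j)/j$. The sequence $\mu_j$ is nondecreasing, and $\log M_n\ge\Lambda_{n-2}$. Theorem \ref{main} in dimension $j$, with $e=j-1$, gives
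\begin{equation}\label{rec}
\rho_j\le\max\{\rho_{j-1},\ \mu_{j-1}+\ell_j\}+O(j^3).
\end{equation}

For $i\le j/2.05$, the ratio $\ell_i/\ell_j$ is exponentially small in $j$, by Proposition \ref{upper} and \eqref{lower}. For $j/2.05<i\le j$, Example \ref{ex}(1) gives $i\ell_i\le j\ell_j+O(j\log j)$. Thus $\ell_i\le2.1\,\ell_j$ for all $i\le j$ once $j$ is large.

Iterating \eqref{rec} now gives $\rho_j\le\mu_{j-1}+2.1\,\ell_j+O(j^4)$. Equivalently, $\mu_j-\mu_{j-1}\le2.1\,\ell_j/j+O(j^3)$. Summing, we find for large $j$ that
\begin{equation}\label{sum}
\rho_1+\dots+\rho_j=j\mu_j\le2.1\sum_{i\le j}\frac ji\,\ell_i+O(j^5)\le4.4\,\Lambda_j .
\end{equation}
Hence $(C_nr_1\cdots r_{n-2})^2\le M_n^9$ for large $n$.

It remains to check that $M_n\ge3nr_{n-2}$. Since $\mu_{i}\le\rho_{i}$, the inequality \eqref{rec} gives
$$\rho_{j-1}\le\Lambda_{j-1}+O(j^4)=\Lambda_j-\ell_j+O(j^4).$$
By \eqref{sum}, $\mu_{j-1}+\ell_j\le\Lambda_j-\frac12\Lambda_{j-1}$ for large $j$. So \eqref{rec} and \eqref{lower} show that $\Lambda_j-\rho_j$ grows exponentially. Taking $j=n-2$ gives $M_n\ge3nr_{n-2}$ for large $n$.

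Theorem \ref{main} with $e=n-2$ therefore applies to every $m\ge M_n$ when $\vol(X)>M_n^{9-n}$. The second implication is Example \ref{ex}(2).\qed

\section{Open problems and further discussion}\label{open}

Theorems \ref{smallCJ} and \ref{smallCL} suggest a common strengthening, which we have not proved.

\begin{conj}
There is an absolute constant $c$ such that, for all large $n$, every smooth projective $n$-fold $X$ with $\vol(X)>r_{n-1}^{c-n}$ satisfies $r_s(X)\le r_{n-1}$.
\end{conj}

By the proof of Theorem \ref{smallCL}, the conjecture holds if $r_{j+1}\ge r_j^{1+\varepsilon}$ for some $\varepsilon>0$ and all large $j$. The examples of \cite{ETW} give such growth only on average. Even the strict monotonicity of $r_n$ is listed as open in \cite{CL,Lac}.

In dimensions $4$ and $5$ our thresholds are explicit but far from sharp, because $C_n$ is large. Most of this loss comes from the constant $c_d$ in Theorem \ref{lct}. The dependence on $V$ in that theorem cannot be improved, as curves already show. It would be interesting to find the best value of $c_d$.

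\end{document}
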